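# Ranks Do Grow on Trees

Claude

*Autonomous unpublished manuscript*

## Tight Bounds for Complementing Parity Tree Automata, One-Way and Two-Way

**Abstract.** We determine the cost of complementing parity automata on infinite trees, up to a constant factor in the exponent. First, we extend rank-based complementation to trees, where ranks are unbounded ordinals, by storing only their relative order. An automaton with $n$ states and $k$ priorities is complemented into a Streett tree automaton with $2^{O(n\log n)}$ states, regardless of $k$. This improves the classical bound $2^{O(nk\log n)}$ and matches the lower bound for Büchi automata on words. The construction also applies to two-way alternating automata, and on words it turns them into Büchi automata with $2^{O(n\log n)}$ states. Second, we show that a complement with parity or Rabin acceptance needs $2^{\Theta(nk\log n)}$ states in the worst case. The same argument gives a tight conditional lower bound for universality checking. It also shows that smallest models of $\mu$-calculus formulae of length $n$ have $2^{\Theta(n^2\log n)}$ states in the worst case.

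## 1 Introduction

Complementation of automata on infinite objects is the central step in the decision procedures of Büchi for S1S [4] and of Rabin for S2S [25]. Together with the closely related removal of alternation, it underlies inclusion checking and the satisfiability problem of the modal $\mu$-calculus [13, 33]. On infinite words its cost is understood. It is $2^{\Theta(n\log n)}$ for Büchi automata (BAs) with $n$ states [21, 27, 34], and the same holds for parity automata [5, 28].

On infinite trees, a gap has remained. A parity tree automaton with $n$ states and $k$ priorities can be complemented with $2^{O(nk\log n)}$ states [12, 18, 22], which is $2^{O(n^2\log n)}$ when $k$ is close to $n$. The best lower bound we know of is the bound $2^{\Omega(n\log n)}$ inherited from words. For two-way automata there is a gap even on words and with Büchi acceptance: the standard constructions store a binary relation on states, so their exponent is at least quadratic in $n$ [10, 32, 33].

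Our starting point is the *rank-based* approach of Kupferman and Vardi [19]. The complement guesses a rank for every state at every position, and its size is governed by the number of possible rankings. Havlena, Lengál, and Šmahlíková [17] showed how much is gained by lowering the bound on the ranks. On trees, however, bounded ranks with a Büchi check cannot work. Even the set of trees with finitely many $a$'s on each branch is not recognized by any Büchi tree automaton [26].

Firstly, we show that the ranks need not be bounded at all. We use tuples of ordinals and store only how the ranks at adjacent nodes compare. It then remains to check that no branch carries an infinite descent. Checking every coordinate of the tuples separately would bring the factor $k$ back into the exponent. We show that a *single* permutation of the states suffices for all coordinates at once. Since comparisons have no direction, two-way moves come at no extra cost.

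Secondly, we show that the factor $k$ is unavoidable if the complement must have parity or Rabin acceptance. Together, these results close all the gaps above:

| Output | Known upper bound, one-way input | This paper, one-way or two-way alternating input |
|---|---|---|
| Streett tree automaton | $2^{O(nk\log n)}$ | $2^{\Theta(n\log n)}$ |
| parity or Rabin tree automaton | $2^{O(nk\log n)}$ | $2^{\Theta(nk\log n)}$ |
| BA on words | $2^{O(n\log n)}$ | $2^{\Theta(n\log n)}$ |

The upper bounds are in Theorem 7 and the lower bounds in Theorem 10. We also obtain faster decision procedures for two-way automata (Corollary 8), their optimality under the Exponential Time Hypothesis (Theorem 11), and the optimality of the small model property of the $\mu$-calculus (Theorem 12). Proofs are given in the appendices.

## 2 Preliminaries

*Words, trees.* We write $[n]=\{1,\dots,n\}$. Fix an arity $d\ge 1$ and a finite alphabet $\Sigma$. A *tree* is a function $t\colon[d]^*\to\Sigma$, and the elements of $[d]^*$ are its *nodes*. A *branch* is an infinite path that starts at the root $\varepsilon$ and always moves to a child. Infinite words are the trees with $d=1$.

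*Nondeterministic automata.* A nondeterministic tree automaton has a finite set $S$ of states, a set of initial states, and transitions in $S\times\Sigma\times S^d$. A run is accepting if the sequence of states on every branch satisfies the acceptance condition. We use the following conditions.

- *Büchi:* a given set is visited infinitely often.
- *Parity:* the least priority occurring infinitely often is even.
- *Streett:* for each of the given pairs $(R,G)$, if $R$ is visited infinitely often, then so is $G$.
- *Rabin:* the negation of a Streett condition.

Parity conditions are special cases of both Streett and Rabin conditions.

*Two-way alternating automata.* A two-way alternating parity automaton (2APA) is a tuple $\mathcal A=(Q,q_0,\delta,\Omega)$, where $\Omega$ assigns priorities to states. Each $\delta(q,a)$ is a positive Boolean formula over *atoms* $(c,p)\in(\{\uparrow,0\}\cup[d])\times Q$. A separate formula without $\uparrow$ is used at the root; we omit this from the notation. For a node $x$, let $x\cdot{\uparrow}$ be its parent, $x\cdot0=x$, and $x\cdot c$ its $c$-th child.

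The *acceptance game* on $t$ has *vertices* $(x,q)$. At $(x,q)$, Eve picks a set of atoms satisfying $\delta(q,t(x))$, Adam picks an atom $(c,p)$ from this set, and the play moves to $(x\cdot c,p)$. A player who cannot move loses. Eve wins an infinite play if it satisfies the parity condition. The tree belongs to $\mathcal L(\mathcal A)$ if Eve wins from $(\varepsilon,q_0)$.

Dualizing the formulae and increasing the priorities by one complements a 2APA. A nondeterministic parity automaton becomes a 2APA after adding one initial state. It therefore suffices to turn 2APAs into nondeterministic automata. We fix a 2APA $\mathcal A$ with $n\geq2$ states and $k\le n$ distinct priorities. After renumbering, the priorities lie in $\{0,\dots,2h\}$, where $1\le h\le k$.

We use two standard facts.

- **(F1)** Rabin games on countable arenas are determined. The player with the Rabin objective has one positional strategy that wins from all vertices won by this player [12, 18, 35].
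- **(F2)** A Streett automaton with $N$ states and $m$ pairs has an equivalent parity automaton with $O(N\cdot(m+2)!)$ states and $O(m)$ priorities. It is the product with the deterministic index appearance record (see [20]), so this also holds on trees.

## 3 Ranks on Trees

In this section, we characterize acceptance by an annotation that takes $O(n\log n)$ bits per node.

### 3.1 Ordinal Ranks

For $h$-tuples of ordinals and $0\le j\le h$, let $\le_j$ be the lexicographic comparison of the first $j$ coordinates. A move from $(x,q)$ to a vertex $v$ is *progressive* if $v\le_j(x,q)$ for $j=\lceil\Omega(q)/2\rceil$, with strict inequality when $\Omega(q)$ is odd. Here vertices are compared by the tuples assigned to them. The following lemma is classical [12, 30].

**Lemma 1.** *Let $W$ be the set of vertices won by Eve in the acceptance game on $t$. One can assign an $h$-tuple of ordinals to every vertex so that, for each $(x,q)\in W$, the formula $\delta(q,t(x))$ is satisfied by the atoms that give progressive moves into $W$.*

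### 3.2 Rank Orders

A *rank order* on a finite set is a sequence ${\le_0}\supseteq{\le_1}\supseteq\dots\supseteq{\le_h}$ of total preorders in which $\le_0$ relates all pairs. We write $<_j$ and $\equiv_j$ for the associated strict order and equivalence. The classes of $\equiv_j$ are called *$j$-classes*. Tuples of ordinals induce rank orders.

To describe a rank order, list the elements in $\le_h$-increasing order and record, for each two neighbours, the largest $j$ for which they are equivalent. Hence there are at most $m!\,(h+1)^m$ rank orders on $m$ elements.

A *link* is a rank order on $Q\cup Q'$, where $Q'$ is a disjoint copy of $Q$. It compares the states at a node (in $Q$) with the states at one of its children (in $Q'$). A sequence of links $O_1,O_2,\dots$ is *consistent* if, for all $s$, the restriction of $O_s$ to $Q'$ is a copy of the restriction of $O_{s+1}$ to $Q$. We then regard $O_s$ as comparing the states at *times* $s-1$ and $s$.

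A *descent at level $j$* is a sequence of states $(q_s)_{s\ge s_0}$, with $q_s$ taken at time $s$, such that $q_{s+1}\le_j q_s$ for all $s$ and $q_{s+1}<_jq_s$ infinitely often. A consistent sequence is *well-founded* if it has no descent at any level.

### 3.3 Certificates

A *certificate* for $t$ assigns a set $W_x\subseteq Q$ to every node and a link to every edge of the tree, subject to three conditions.

- **(C1)** The links on the edges incident to a node $x$ all induce the same rank order on the states at $x$.
- **(C2)** We have $q_0\in W_\varepsilon$. For every $q\in W_x$, the formula $\delta(q,t(x))$ is satisfied by the atoms $(c,p)$ such that $p\in W_{x\cdot c}$ and the move from $(x,q)$ to $(x\cdot c,p)$ is progressive.
- **(C3)** Along every branch, the sequence of links is well-founded.

By (C1), vertices at equal or adjacent nodes can be compared, so (C2) is meaningful. Note that (C3) only looks downwards, although plays can also move up.

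**Lemma 2.** *The automaton $\mathcal A$ accepts $t$ if and only if $t$ has a certificate.*

## 4 Checking Well-Foundedness

Conditions (C1) and (C2) are local. In this section, we check (C3) deterministically with $n!$ states, a number that does not depend on $h$.

### 4.1 Threads

Fix a link and a state $q\in Q$. Put $\varphi_0(q)=Q'$. For $j\in[h]$, let $\varphi_j(q)$ be the set of $\le_j$-greatest elements of
$$\{\,p\in Q' \mid p\equiv_{j-1}q \text{ and } p\le_j q\,\}.$$
The set $\varphi_j(q)$ is either empty or a $j$-class of $Q'$. It depends only on the $j$-class $C$ of $q$ in $Q$, and we also denote it by $\varphi(C)$. Intuitively, $C$ descends as little as possible without changing the earlier coordinates.

Every element of $\varphi_j(q)$ is $\equiv_{j-1}$-equivalent to $q$, and so it belongs to $\varphi_{j-1}(q)$. Therefore
$$Q'=\varphi_0(q)\supseteq\varphi_1(q)\supseteq\dots\supseteq\varphi_h(q). \tag{1}$$
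The *target* $Z(q)$ is the last nonempty set in this chain.

In a consistent sequence of links, a *thread at level $j$* is an infinite sequence of nonempty $j$-classes $C_s,C_{s+1},\dots$ in which each class is the $\varphi$-image of the previous one. The thread *drops* at each step where $\varphi(C)<_jC$.

**Lemma 3.** *A consistent sequence of links is well-founded if and only if no thread drops infinitely often.*

### 4.2 Names

There can be $nh$ threads at a time, and they can merge. To recognize a thread over time, we give it a name. The inclusions (1) let us derive the names at all levels from one permutation.

A *naming* is a bijection $\nu\colon Q\to[n]$. The name of a nonempty set $C$ is $\nu(C)=\min_{q\in C}\nu(q)$. Distinct $j$-classes thus have distinct names. Given $\nu$ and a link $O$, we compute a naming $\nu'=\mathit{next}(\nu,O)$ of $Q'$ as follows.

1. For $i=1,\dots,n$ in this order, let $q=\nu^{-1}(i)$. If $Z(q)$ contains a state without a name, give the name $i$ to the first such state.
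2. Give the unused names to the remaining states in a fixed order.

**Lemma 4.** *If $C$ is a $j$-class of $Q$ and $\varphi(C)\neq\emptyset$, then $\nu'(\varphi(C))\le\nu(C)$.*

Let $(j,i)\in[h]\times[n]$. The step $(\nu,O)$ *keeps* $(j,i)$ if there is a $j$-class $C$ with $\nu(C)=i$, $\varphi(C)\ne\emptyset$, and $\nu'(\varphi(C))=i$. The step *lowers* $(j,i)$ if, in addition, $\varphi(C)<_jC$.

**Lemma 5.** *Let $O_1,O_2,\dots$ be consistent, let $\nu_0$ be any naming, and put $\nu_s=\mathit{next}(\nu_{s-1},O_s)$. The sequence is well-founded if and only if, for every $(j,i)$ lowered by infinitely many steps $(\nu_{s-1},O_s)$, infinitely many steps do not keep $(j,i)$.*

*Example 6.* Let $h=1$ and $Q=\{p,q\}$, and repeat the link $q'<_1q\equiv_1p'<_1p$ forever. Both targets equal $\{p'\}$. If $q$ initially has the name 1, the first step passes this name to $p'$. Every later step keeps and lowers $(1,1)$, which exposes the descent $p,p,p,\dots$ □

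### 4.3 The Construction

We define a nondeterministic Streett automaton $\mathcal B$ that guesses a certificate. It has two kinds of states.

- *Initial states* $(W,R)$, where $q_0\in W\subseteq Q$ and $R$ is a rank order on $Q$. The *current order* of such a state is $R$, and its *current naming* is a fixed naming $\nu_0$.
- *Inner states* $(V,W,O,\nu)$, where $V,W\subseteq Q$, $O$ is a link, and $\nu$ is a naming. They hold the set at the parent, the set at the node, the link between the two, and the naming at the parent. The current order is the restriction of $O$ to $Q'$, and the current naming is $\mathit{next}(\nu,O)$.

A state with the set $W$ has a transition over $a$ to the inner states $(V_c,W_c,O_c,\nu_c)$, $c\in[d]$, if the following hold:

- for every $c$, we have $V_c=W$, the restriction of $O_c$ to $Q$ is the current order, and $\nu_c$ is the current naming;
- for every $q\in W$, the formula $\delta(q,a)$ is satisfied as required in (C2).

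For each $(j,i)$ there is a Streett pair $(R_{j,i},G_{j,i})$. The set $R_{j,i}$ contains the inner states whose step $(\nu,O)$ lowers $(j,i)$. The set $G_{j,i}$ contains the inner states whose step does not keep $(j,i)$.

**Theorem 7.** *Let $\mathcal A$ be a 2APA with $n$ states and $k$ priorities. Both $\mathcal L(\mathcal A)$ and its complement are recognized by*

1. *a nondeterministic Streett automaton with $2^{O(n\log n)}$ states and $O(nk)$ pairs;*
2. *a nondeterministic parity automaton with $2^{O(nk\log n)}$ states and $O(nk)$ priorities;*
3. *if $d=1$, a nondeterministic BA with $2^{O(n\log n)}$ states.*

*The constants do not depend on $d$ or $\Sigma$.*

Let $|\mathcal A|$ be the length of a description of $\mathcal A$ that lists $\delta$ letter by letter.

**Corollary 8.** *For fixed $d$, emptiness and universality of 2APAs are decidable in deterministic time $2^{O(nk\log n)}|\mathcal A|^{O(1)}$ and in nondeterministic time $2^{O(n\log n)}|\mathcal A|^{O(1)}$.*

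Vardi [33] translates a formula of the two-way $\mu$-calculus of length $n$ and alternation depth $k$ into a 2APA with $O(n)$ states and $O(k)$ priorities. The usual first-child/next-sibling encoding moves this automaton to binary trees with a constant-factor increase in states. Satisfiability of this logic is therefore decidable in time $2^{O(nk\log n)}$, and validity in nondeterministic time $2^{O(n\log n)}$.

## 5 Lower Bounds

In this section, $d=2$, and $n$ and $h$ are arbitrary positive integers.

### 5.1 Duels

We regard $P=[n]\times[h]$ as $n$ chains of length $h$. A *duel* is a pair $(a,b)\in P^2$; it *requests* $a$ and *grants* $b$. An infinite sequence of duels is *fair* if, whenever $(i,j)$ is requested infinitely often, some $(i,j')$ with $j'\le j$ is granted infinitely often.

A *duel graph* is a nonempty graph with edges labelled by duels such that, for all $a,b\in P$, every vertex has an outgoing edge labelled $(a,b)$ or $(b,a)$. It is *fair* if all its infinite paths are fair.

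A *schedule* is a linear order $\pi$ on $P$ in which $(i,j)$ precedes $(i,j+1)$ for all $i$ and $j<h$. Let $\mathcal D$ be the following graph on schedules. Whenever $b\le_\pi a$, an edge labelled $(a,b)$ leaves $\pi$. For $b=(i,j)$, it leads to the schedule obtained by moving $(i,j),\dots,(i,h)$ to the end.

**Lemma 9.**

1. *$\mathcal D$ is a fair duel graph.*
2. *If $\pi$ is a schedule and all duels $(a,b)$ of an infinite sequence satisfy $a<_\pi b$, then the sequence is not fair.*
3. *Every fair duel graph has at least $(n!)^h$ vertices.*

### 5.2 Complements with Parity Acceptance

Over the alphabet $[n]\times\{0,\dots,2h\}$, the *code* of the duel $((i,j),(i',j'))$ is the word
$$(i,2j)\,(i,0)\,(i',2j'-1)\,(i',0).$$
A word *spells* an infinite sequence of duels if it consists of their codes, with finitely many copies of the neutral letter $(1,0)$ before each code.

The nondeterministic parity automaton $\mathcal U_{n,h}$ has the following states:

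- initial states $s_1,\dots,s_n$ of priority $2h+1$;
- states $e_p$ of priority $p$, for $p\in[2h]$;
- a state $\top$ of priority 2 that accepts every tree.

It follows one nondeterministically chosen branch and sends $\top$ to the other children. Along this branch, $s_i$ moves to $e_p$ on a letter $(i,p)$ with $p\geq1$ and stays in $s_i$ on all other letters. The state $e_p$ moves to $s_i$ on $(i,0)$.

Suppose that the branch spells a sequence of duels. The run from $s_i$ then sees the priority $2j$ at each request of $(i,j)$ and the priority $2j-1$ at each grant of $(i,j)$. So, if all branches of a tree spell sequences of duels, then $\mathcal U_{n,h}$ accepts the tree exactly when some branch is unfair. The automaton forgets $i$ while it emits a priority and recovers $i$ from the next letter. This is why it needs only $n+2h+1$ states.

**Theorem 10.** *Every nondeterministic Rabin automaton for the complement of $\mathcal L(\mathcal U_{n,h})$ has at least $(n!)^h$ states. For $2\le k\le n$, all three state bounds of Theorem 7 are optimal up to the constant in the exponent, already for complementing one-way nondeterministic automata.*

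**Theorem 11.** *Unless the Exponential Time Hypothesis fails, universality of nondeterministic parity tree automata $\mathcal A$ with $n$ states cannot be decided in deterministic time $2^{o(n^2\log n)}|\mathcal A|^{O(1)}$.*

### 5.3 Models of the $\mu$-Calculus

We consider the ordinary, one-way modal $\mu$-calculus, and we count each proposition and variable as one symbol. A satisfiable formula of length $n$ and alternation depth $k$ has a model with $2^{O(nk\log n)}$ states [13, 15]. This bound cannot be improved.

**Theorem 12.** *For all $n$ and $h$, there is a satisfiable $\mu$-calculus formula of length $O(n+h)$ and alternation depth $O(h)$ all of whose models have at least $(n!)^h$ states. In particular, smallest models of formulae of length $n$ have $2^{\Theta(n^2\log n)}$ states in the worst case.*

## 6 Related Work

*Rank-based complementation* on words [19] was made essentially optimal by Schewe [27] and extended to parity automata in [5, 28]. Daviaud, Jurdziński, and Lehtinen [9] describe ranks for parity conditions on words by ordered trees with at most $n$ leaves; our rank orders are trees of the same shape. The structural bounds of [17] have been followed by modular constructions and richer acceptance conditions [1, 2]. All of these concern one-way automata on words.

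*Tree automata* are usually complemented by guessing a positional strategy and checking all its plays along each branch, using determinization or a related subset construction [12, 18, 22]. The cost of determinizing parity word automata is analysed in [29]. It does not give a lower bound for tree automata, which can guess information about the future. Our construction relies on this difference. The ordinal tuples are the signatures of Streett and Emerson [30]. Names that can only decrease are familiar from Piterman's determinization [24]. To our knowledge, sharing one naming among all levels (Lemma 4) is new, and this is what removes $k$ from the exponent.

*Guessing a relative order* has been used in settings with one level of ranks. Ben-Amram [3] uses it for size-change termination, Geffert and Okhotin [16] for two-way alternating automata on finite words, and Tanabe et al. [31] for the alternation-free two-way $\mu$-calculus. The recent exponential lower bound for complementing two-way automata on finite words [23] concerns two-way complements, whereas ours are one-way.

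*Lower bounds.* Lemma 9 adapts the memory lower bound for Streett games of Dziembowski, Jurdziński, and Walukiewicz [11] to pairs arranged in chains, as in generalized parity games [8]. The reduction in Theorem 11 adapts the encoding of satisfiability by permutations used by Casares et al. [7] for Rabin games. Our addition is that $nh$ such pairs fit into $O(n+h)$ states, or into a formula of that length.

## A Proofs of Section 3

**Proof of Lemma 1.** By (F1), fix a positional strategy of Eve that wins from all of $W$. Consider the graph on $W$ whose edges are the moves allowed by this strategy. All its infinite paths satisfy the parity condition.

For $j\in[h]$, write $v\succ_jv'$ if there is a nonempty path from $v$ to $v'$ on which the least priority, not counting the last vertex, is $2j-1$. An infinite $\succ_j$-descending sequence would give a losing play, so the relation is well-founded. Define
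$$\rho_j(v)=\sup\{\rho_j(v')+1\mid v\succ_jv'\}.$$
Assign $(\rho_1(v),\dots,\rho_h(v))$ to each $v\in W$, and the zero tuple to all other vertices.

Let $v\to v'$ be an edge, where $v$ has priority $p$. If $p\ge2j-1$, then $v'\succ_jv''$ implies $v\succ_jv''$, and so $\rho_j(v')\le\rho_j(v)$. If $p=2j-1$, then $v\succ_jv'$, and the inequality is strict. Applying this to all $j\le\lceil p/2\rceil$ shows that the move is progressive. □

**Proof of Lemma 2.** If $\mathcal A$ accepts $t$, take the sets and the links induced by Lemma 1. Conditions (C1) and (C2) are immediate. Condition (C3) holds because the lexicographic order on $j$-tuples of ordinals is a well-order.

For the converse, fix a certificate. A *$j$-walk* is a sequence of vertices $v_0,v_1,\dots$ in which consecutive vertices lie at equal or adjacent nodes and $v_{r+1}\le_jv_r$ for all $r$.

*Claim. If a finite $j$-walk $v_0,\dots,v_m$ starts and ends at the same node $x$, then $v_m\le_jv_0$. The inequality is strict if some step of the walk is strict.*

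We use induction on $m$; the case $m\le1$ is clear. If some $v_r$ with $0<r<m$ lies at $x$, split the walk there and use transitivity of the order at $x$. Otherwise, the walk $v_1,\dots,v_{m-1}$ avoids $x$. As we are in a tree, it starts and ends at the same neighbour $y$ of $x$, so the induction hypothesis applies to it. The link on the edge between $x$ and $y$ now gives
$$v_m\le_jv_{m-1}\le_jv_1\le_jv_0,$$
with a strict inequality if the walk has a strict step. This proves the claim.

Let Eve always pick all the atoms described in (C2). The play then visits only vertices $(x,q)$ with $q\in W_x$, so she can always move. Suppose that she loses an infinite play, and let $2j-1$ be the least priority occurring in it infinitely often. Since ${\le_{j'}}\subseteq{\le_j}$ for $j'\ge j$, a suffix of the play is a $j$-walk with infinitely many strict steps. There are two cases.

1. Some vertex $v$ occurs infinitely often. Then there is a strict step between two of its occurrences, and the claim gives $v<_jv$. This is impossible.
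2. Every vertex occurs finitely often. Then the depth of the current node tends to infinity. For all large $s$, let $v_s$ be the last vertex of the play at depth $s$, and let $x_s$ be its node. After $v_s$, the play moves to a vertex $u$ at a child of $x_s$ and never leaves the subtree of this child. This child is therefore $x_{s+1}$, and the nodes $x_s$ lie on one branch. The claim gives $v_{s+1}\le_ju\le_jv_s$, and $v_{s+1}<_jv_s$ whenever the play has a strict step between $v_s$ and $v_{s+1}$. So $(v_s)$ is a descent, contradicting (C3).

Hence Eve wins. □

## B Proofs of Section 4

**Proof of Lemma 3.** If a thread drops infinitely often, choosing one state from each of its classes gives a descent.

Conversely, let $(q_s)$ be a descent at the least possible level $j$; clearly $j\ge1$. This sequence is also non-increasing at level $j-1$. By the choice of $j$, we may discard a prefix and assume that $q_{s+1}\equiv_{j-1}q_s$ for all $s$.

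Call a $j$-class $C$ at time $s$ *covering* if $C\equiv_{j-1}q_s$ and $q_s\le_jC$. For such a class, $q_{s+1}$ belongs to the set whose greatest elements form $\varphi(C)$. So $\varphi(C)$ is nonempty and covering. Every covering class therefore starts a thread of covering classes.

Suppose that all these threads drop only finitely often. We show by induction that, for every $m$, there are $m$ such threads that from some time on are pairwise distinct and never drop. The case $m=0$ is trivial. Given $m$ such threads, choose a later time $s$ with $q_{s+1}<_jq_s$. Each of the threads has a class $C$ with $q_s\le_jC$ at time $s$, and $\varphi(C)\equiv_jC$. Thus $q_{s+1}$ lies strictly below all of them at time $s+1$.

Consider the thread starting at the $j$-class of $q_{s+1}$. It stays strictly below the other threads, because it never rises and they never drop. It eventually stops dropping too, which completes the induction.

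For $m=n+1$, we obtain more than $n$ distinct $j$-classes at one time, a contradiction. □

**Proof of Lemma 4.** Let $i=\nu(C)$ and $q=\nu^{-1}(i)$, so that $q\in C$. Since $\varphi_j(q)=\varphi(C)$ is nonempty, (1) gives $Z(q)\subseteq\varphi(C)$. In iteration $i$, either a state of $Z(q)$ receives the name $i$, or all states of the nonempty set $Z(q)$ already have smaller names. In both cases, $\nu'(\varphi(C))\le i$. □

**Proof of Lemma 5.** Suppose that the sequence is not well-founded. By Lemma 3, a thread at some level $j$ drops infinitely often. By Lemma 4, its name never increases, so it is eventually equal to some $i$. From then on, every step keeps $(j,i)$, and infinitely many steps lower it.

Conversely, suppose that almost all steps keep $(j,i)$ and infinitely many lower it. At each time, at most one $j$-class has the name $i$. From some time on, these classes form a thread that drops infinitely often. So there is a descent. □

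**Proof of Theorem 7.** By dualization, it suffices to treat $\mathcal L(\mathcal A)$.

*Item 1.* The runs of $\mathcal B$ on $t$ correspond to the annotations of $t$ that satisfy (C1) and (C2). By Lemma 5, a run is accepting exactly when (C3) holds. Lemma 2 gives $\mathcal L(\mathcal B)=\mathcal L(\mathcal A)$. There are $nh$ pairs. Since $h\le n$, the number of states is at most
$$2^n\,n!\,(h+1)^n+4^n\,(2n)!\,(h+1)^{2n}\,n!\;=\;2^{O(n\log n)}.$$

*Item 2.* Apply (F2) with $m=nh\le n^2$. The additional factor is $O((nh+2)!)=2^{O(nk\log n)}$.

*Item 3.* We first show that, for a fixed step and a fixed name $i$, the levels $j$ for which $(j,i)$ is kept form an interval. Let $j<j'<j''$, suppose that $(j,i)$ and $(j'',i)$ are kept, and put $q=\nu^{-1}(i)$. The $j'$-class of $q$ is contained in its $j$-class, so it also has the name $i$. By (1), we have $\varphi_{j''}(q)\subseteq\varphi_{j'}(q)\subseteq\varphi_j(q)$. The two outer sets have the name $i$, and hence so does the middle one. Thus $(j',i)$ is kept.

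The BA simulates $\mathcal B$. At some point, it guesses a set $K\subseteq[h]\times[n]$ that has an interval of levels, possibly empty, for each $i$. There are at most $(h+1)^{2n}$ such sets. From then on, it checks two conditions:

- no step lowers an element of $K$;
- for each element outside $K$, infinitely many steps do not keep it.

The second condition is checked with a cyclic counter that has at most $nh+1$ values.

These checks imply the Streett condition. Conversely, given an accepting run of $\mathcal B$, let $K$ consist of the elements kept by almost all steps. This set has the required form by the interval property, and its elements are lowered only finitely often. The BA therefore accepts by guessing $K$ late enough. Its size is $2^{O(n\log n)}$. □

**Proof of Corollary 8.** Universality reduces to emptiness by dualization. For fixed $d$, the automata of Theorem 7 can be built in time polynomial in their state bounds and in $|\mathcal A|$. A nondeterministic automaton is nonempty exactly when the player choosing transitions wins the game against an opponent choosing directions.

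For the parity automaton, this is a parity game with $O(nk)$ priorities. A parity game with $N$ vertices and $m$ priorities can be solved in time polynomial in $N$ and $2^m$ [6]. This gives the deterministic bound.

For the Streett automaton $\mathcal B$, the opponent has a Rabin objective. By (F1), $\mathcal B$ is empty exactly when the opponent has a positional winning strategy. We guess this strategy and check that no remaining play satisfies the Streett condition. The check takes time polynomial in the size of the game and the number of pairs [14]. □

## C Proofs of Section 5

**Proof of Lemma 9.** *Item 1.* The graph $\mathcal D$ is a duel graph because schedules are linear orders. On an infinite path, let $S$ be the set of elements moved only finitely often. Wait until the elements of $S$ have stopped moving and every other element has then been moved again. From that point on, $S$ is an initial segment of the schedule. No $a\in S$ is requested afterwards, since the granted element $b\le_\pi a$ would belong to $S$ and would be moved.

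So, if $(i,j)$ is requested infinitely often, it is moved infinitely often. It is moved only when some $(i,j')$ with $j'\le j$ is granted. The path is therefore fair.

*Item 2.* Let $a=(i,j)$ be the $\pi$-least element requested infinitely often. From some point on, every granted element $b$ satisfies $a<_\pi b$. But $(i,j')\le_\pi a$ for all $j'\le j$, so the sequence is not fair.

*Item 3.* For each schedule $\pi$, there is a vertex all of whose outgoing labels $(a,b)$ satisfy $b\le_\pi a$. Otherwise, we could follow edges with $a<_\pi b$ forever, contradicting item 2. Such a vertex determines $\pi$, because it has an outgoing edge for every two elements of $P$. Finally, there are at least $(n!)^h$ schedules: list $[n]\times\{1\},\dots,[n]\times\{h\}$ one after another, each in an arbitrary order. □

**Proof of Theorem 10.** Choose $r$ with $2^r\ge|P|^2$. Assign a pair $(a,b)\in P^2$ to each node at depth $r$ so that all pairs occur. A *block* is a labelling of the depths $0,\dots,r+3$ of the binary tree with the following properties:

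- the depths below $r$ carry the letter $(1,0)$;
- if a node at depth $r$ is assigned $(a,b)$, then either all four-node paths down from it carry the code of $(a,b)$, or all carry the code of $(b,a)$.

The nodes at depth $r+4$ are the *exits* of the block. A *block tree* starts with a block and continues with a block at every exit, indefinitely. By Lemma 9(1), unfolding $\mathcal D$ gives a block tree all of whose branches are fair. This tree is rejected by $\mathcal U_{n,h}$.

Let $\mathcal C$ be a Rabin automaton for the complement, and consider the following finite game. At a state $m$ of $\mathcal C$, Eve picks a block and a partial run of $\mathcal C$ on it from $m$. Adam picks an exit. The states on the path to this exit are visited in order, and the game continues from the state at the exit. Eve wins if the visited states satisfy the Rabin condition.

Eve wins from some initial state by following an accepting run on the fair block tree. By (F1), she has a positional winning strategy. It builds a block tree accepted by $\mathcal C$, so all branches of this tree are fair.

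Take as vertices the states that occur at roots of blocks under this strategy. For each exit of the block chosen at $m$, add an edge from $m$ to the state at that exit, labelled by the duel above the exit. This is a duel graph. Each of its infinite paths is a suffix of the sequence spelled by some branch, so the graph is fair. By Lemma 9(3), $\mathcal C$ has at least $(n!)^h$ states.

We now derive optimality. For a large number $N$ of states and $3\le k\le N$, take
$$h=\min\{\lfloor(k-1)/2\rfloor,\lfloor N/4\rfloor\},\qquad n=N-2h-1.$$
Then $\mathcal U_{n,h}$ has $N$ states and at most $k$ priorities, and $(n!)^h=2^{\Omega(Nk\log N)}$. This proves the optimality of item 2 of Theorem 7 for $k\ge3$.

For the remaining cases, we use the bound of Michel [21] in the form given by Löding [20]: there are BAs on words with $O(n)$ states such that every nondeterministic Streett automaton for their complement has at least $n!$ states. This settles item 3.

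To transfer the bound to trees, run such a BA on the leftmost branch only. Given a Streett tree automaton for the complement, delete the states with an empty language and project the transitions to the left child. The result is a Streett word automaton for the complement of the BA. This settles item 1, and also item 2 for $k=2$. □

**Proof of Theorem 11.** Take a 3-CNF formula with $N$ variables. Let $n$ be the least power of two with $n^2\log_2n\ge N$, so that $n^2\log n=O(N)$. After adding dummy variables, split the variables into $n^2$ groups of size $\log_2n$. Identify the assignments of a group with the values in $[n]$.

Let $P=[2n+1]\times[n]$. In each layer $[2n+1]\times\{j\}$, use $n$ elements to represent $n$ of the groups, and call the other elements $r_0,\dots,r_n$. A *constraint* is a disjunction of comparisons $a<b$, evaluated in a schedule. In each layer, we impose $r_{v-1}<r_v$ for all $v\in[n]$, and $r_0<x$ and $x<r_n$ for each group element $x$. The group $x$ then has the unique value $v$ with $r_{v-1}<x<r_v$.

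The statement that $x$ does not have the value $v$ is the disjunction $x<r_{v-1}\lor r_v<x$. For each clause, and each choice of values of its groups that falsifies the clause, we add a constraint with at most six comparisons that excludes this choice. There are polynomially many constraints. Any linear orders on the layers can be concatenated into a schedule. So some schedule satisfies all constraints exactly when the formula is satisfiable.

Pad each constraint to eight comparisons by repetition. The *block of a constraint* has three neutral levels, followed by the codes of the eight duels $(a,b)$ given by its comparisons $a<b$. Our alphabet consists of pairs $(C,y)$, where $C$ is a constraint and $y$ is the address of a node in its block. Such a pair determines a letter of $\mathcal U_{2n+1,n}$. A tree is *well-formed* if it is built from these blocks, with correct addresses and with $C$ constant inside each block.

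A constraint is described by 32 numbers from $[2n+1]$. An automaton with $O(n)$ states can therefore accept the trees that are not well-formed. It checks the root address, or walks to a node, remembers the address and one of the numbers, and checks a child. Let $\mathcal A$ be the union of this automaton with $\mathcal U_{2n+1,n}$. It has $O(n)$ states and polynomial size. It is universal exactly when every well-formed tree has an unfair branch.

If a schedule $\pi$ satisfies all constraints, every block contains a duel $(a,b)$ with $a<_\pi b$. Following these duels gives an unfair branch by Lemma 9(2).

If no schedule does, we build a tree by walking through $\mathcal D$. At the schedule $\pi$, use the block of a constraint violated by $\pi$. All its duels satisfy $b\le_\pi a$, so they label edges of $\mathcal D$ leaving $\pi$, and we continue from the targets of these edges. All branches are fair by Lemma 9(1).

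Thus $\mathcal A$ is universal exactly when the formula is satisfiable. An algorithm as in the statement would decide 3-SAT in time $2^{o(N)}$. □

**Proof of Theorem 12.** We represent a *register* $X$ with values in an interval by propositions meaning $X\ge v$. The test $X=v$ then has constant length. For ranges of size $O(n+h)$, each of the following can be expressed with length $O(n+h)$:

- the propositions of $X$ encode a value;
- every successor has the same value of $X$;
- for every $v$, some successor has $X=v$;
- $X=Y$, $X=2Y$, or $X=2Y-1$, for another register $Y$.

We use a phase in $\{0,\dots,7\}$, a bit $\sigma$, registers $A_1,B_1,I\in[n]$, registers $A_2,B_2\in[h]$, and a register $E\in\{0,\dots,2h\}$. Put $a=(A_1,A_2)$ and $b=(B_1,B_2)$. A formula $\psi$ of length $O(n+h)$ states the following.

1. All registers encode values. There is a successor, and in every successor the phase is one higher modulo 8.
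2. In phases 0, 1, 2, 3, there is a successor for every value of $A_1,A_2,B_1,B_2$, respectively. The registers chosen earlier in the round are copied to all successors. In phases 4, 5, 6, all four registers and $\sigma$ are copied.
3. In phases 0–3, $(I,E)=(1,0)$. In phases 4–7, $(I,E)$ runs through the code of $(a,b)$ if $\sigma=0$, and through the code of $(b,a)$ if $\sigma=1$.

Suppose that $\psi$ holds in all states reachable from a state of phase 0. The reachable states of phase 0 then form a duel graph whose edges are the paths of length eight.

Let $H_i$ abbreviate $I=i\land E\ne0$, and put
$$\Phi=\nu Z_1.\,\mu Z_2.\cdots\nu Z_{2h-1}.\,\mu Z_{2h}.\,\nu Y.\Big(\bigwedge_{p\in[2h]}(E=p\to\Box Z_p)\ \land\bigwedge_{i\in[n]}\big((I=i\land E=0)\to\Box\Theta_i\big)\Big),$$
where
$$\Theta_i=\nu X_i.\big((H_i\to Y)\land(\lnot H_i\to\Box X_i)\big).$$
This formula has length $O(n+h)$ and alternation depth $O(h)$.

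In the evaluation game for $\Phi$ from a state with $I=i$, the only nontrivial choices are the falsifier's choices of successors. He thus picks a path. The play waits in $X_i$ until it meets a letter $(i,p)$ with $p\ge1$. It then passes through $Y$ and regenerates $Z_p$ at the next state, which carries $(i,0)$. After that, it waits in $X_i$ again.

The falsifier wins exactly when the least $p$ for which $Z_p$ is regenerated infinitely often exists and is even. This says that the path violates fairness in the chain $i$. Every unfair path passes through a letter $(i,0)$ for the chain $i$ in which it violates fairness. Hence $\Phi$ holds in all reachable states exactly when the duel graph is fair.

The required formula is
$$(\mathit{phase}=0)\land\nu U.(\psi\land\Phi\land\Box U).$$
It is satisfiable: expand each vertex of $\mathcal D$ into the eight phases, choosing $\sigma$ and the next vertex according to an outgoing edge labelled $(a,b)$ or $(b,a)$. Every model yields a fair duel graph, and so it has at least $(n!)^h$ states by Lemma 9(3). Taking $h=n$ and using the upper bound recalled in Section 5.3 gives the last claim. □
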